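# Implosions of a Compressible Gas That Reflect No Shock

Claude

*Autonomous unpublished manuscript*

*Keywords*: Compressible Euler equations, implosion, continuation past blow-up, self-similar, invariant regions, sonic node, relativistic fluid.

*Abstract.* We prove that an implosion from smooth data can be followed by a smooth flow. For the three-dimensional Euler equations of a monatomic gas we construct a solution with positive density that is real-analytic on all of space-time except one point, where the density and the pressure are unbounded. The pressure vanishes only at the central particle. The same smooth rebound occurs for all spherically symmetric data whose pressure vanishes there to sixth order and whose Taylor coefficients satisfy an open condition. It also occurs in a flow of finite mass and energy that exists for all later times. For the relativistic Euler equations with sound speed close to that of light we obtain implosions with everywhere positive pressure. These are analytic before the collapse and continue as classical solutions with any prescribed finite number of derivatives.

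## 1. Introduction.

This paper concerns what a compressible gas does after it implodes, that is, after its density or pressure has become infinite at a point. In the classical picture a shock is reflected from the center. This is the case for Guderley's converging shock [5, 9], as proved by Jang, Liu and Schrecker [6].

Implosions from smooth data are more recent. Isentropic ones were constructed, up to the time of collapse, by Merle, Raphaël, Rodnianski and Szeftel [12]; see also [1]. Shao, Wei and Zhang [14] did the same for relativistic fluids. Chen, Shkoller and Vicol [3] found smooth non-isentropic implosions, with positive density and with a pressure that vanishes at the center. Chen, Cialdea, Shkoller and Vicol [2] continued the ground state of [3] past the collapse and again found a reflected shock.

Jenssen [7] showed that blow-up of the amplitude does not by itself force a shock. His solutions, however, are pieced together on sonic cones before as well as after the collapse, and they are only asserted to be continuous. This leaves the following question.

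*Can a flow with smooth initial data implode and then go on as a classical solution?*

We answer it affirmatively, with two constructions in three space dimensions. To our knowledge these are the first smooth implosions with a shock-free continuation.

The first construction is for the monatomic gas, in the class of smooth solutions used in [3]. Its basic member is the flow that passes at time zero through the state
$$\rho=|x|^{-2},\qquad \mathbf u=0,\qquad p=|x|^{-4/3}.$$
We show that this flow is analytic at every point of space-time other than the origin. The main task is to keep one orbit of a planar system away from the sonic curve, which we do with two invariant regions. A change of variables then makes the center and the time of collapse regular for the partial differential equation as well. This allows us to drop self-similarity.

The second construction shows that a cold center is not essential for a relativistic fluid. Here the orbit must cross two sonic points. When the sound speed equals the speed of light there is an explicit solution with an $n$-th root singularity on the light cone. We show that a slightly smaller sound speed removes this singularity on the incoming cone and weakens it to class $C^{n-1}$ on the outgoing one. The complete statement is in Section 8. No numerical computation is used.

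We do not decide the question for a Newtonian gas whose pressure is positive everywhere. Nor do we address uniqueness among weak solutions.

Several ideas come from earlier work. The use of the orbit that is at rest at the time of collapse, together with time reversal, is from Jenssen [7]; see also [8] for bounded flows. Adjusting the similarity exponent to cross a sonic node smoothly is the method of [12, 1, 14]. Invariant regions and the joining of orbits at sonic stationary points are standard for self-similar flows; see for example [9, 15]. The variables of Section 2 reflect the classical projective symmetry of the monatomic gas, for which we refer to Serre [13].

## 2. The problem.

The Euler equations of a monatomic gas in $\mathbb R^3$ are
$$
\begin{aligned}
&\rho_t+\operatorname{div}(\rho\mathbf u)=0,\\
&(\rho\mathbf u)_t+\operatorname{div}(\rho\mathbf u\otimes\mathbf u)+\nabla p=0,\\
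&E_t+\operatorname{div}((E+p)\mathbf u)=0,\qquad E=\tfrac12\rho|\mathbf u|^2+\tfrac32p .
\end{aligned}\tag{2.1}
$$
We consider spherically symmetric flows, $\mathbf u=u\,x/r$ with $r=|x|$. Let $r(t,y)$ be the radius of the sphere that encloses the mass $4\pi y^3/3$, and put $z=y^2$. In a smooth flow the entropy depends only on $y$. We take it in the form
$$p=\kappa(z)\,z^3\rho^{5/3},$$
with $\kappa$ smooth and positive. Then (2.1) reduces to
$$
\rho=\frac{y^2}{r^2r_y},\qquad u=r_t,\qquad r_{tt}=-\frac{r^2}{y^2}\,p_y. \tag{2.2}
$$

We introduce polar coordinates in the half-plane $z\ge0$ and a new unknown $\phi$:
$$
z=R\cos\theta,\qquad t=R\sin\theta,\qquad r=yR\,\phi(\theta,z),\qquad |\theta|\le\frac\pi2 . \tag{2.3}
$$
In the variables $(\theta,z)$, the operator $y\partial_y$ at fixed $t$ becomes
$$D=2z\,\partial_z-\sin2\theta\,\partial_\theta .$$
We have $DR=2R\cos^2\theta$, $R_t=\sin\theta$ and $\theta_t=R^{-1}\cos\theta$. With
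$$\psi\equiv(1+2\cos^2\theta)\phi+D\phi$$
we obtain
$$
r_y=R\psi,\qquad \rho=\frac1{R^3\phi^2\psi},\qquad u=y(\phi\sin\theta+\phi_\theta\cos\theta), \tag{2.4}
$$
and $r_{tt}=yz^2R^{-3}(\phi_{\theta\theta}+\phi)$. All powers of $y$ and $R$ cancel from the momentum equation, which becomes
$$
\phi_{\theta\theta}+\phi=-\phi^2\,\bigl(D+6-10\cos^2\theta\bigr)\Bigl[\kappa\,(\phi^2\psi)^{-5/3}\Bigr]. \tag{2.5}
$$
The principal part of (2.5) is $\phi_{\theta\theta}-qD^2\phi$, and the coefficient of $\phi_{\theta\theta}$ is $1-K$, where
$$
q\equiv\tfrac53\,\kappa\,\phi^{-4/3}\psi^{-8/3},\qquad K\equiv q\sin^22\theta .
$$
We call a smooth solution of (2.5) *regular* if
$$\phi>0,\qquad\psi>0,\qquad K<1. \tag{2.6}$$

*Regular solutions are shock-free implosions.* Suppose that $\phi$ is regular on $[-\pi/2,\pi/2]\times[0,z_0]$. Let $Y\in\mathbb R^3$ be a label with $|Y|=y$. The flow map is
$$X(t,Y)=R\,\phi(\theta,|Y|^2)\,Y .$$
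The functions $R$ and $\theta$ are the modulus and the argument of $|Y|^2+it$, so they are analytic for $(t,Y)\ne(0,0)$. The Jacobian of $X$ in $Y$ is $R^3\phi^2\psi$, and $r$ is increasing in $y$. Hence $(t,Y)\mapsto(t,X)$ is a homeomorphism onto its image and a diffeomorphism away from the origin.

It follows that $(\rho,\mathbf u,p)$ is smooth except at $(t,x)=(0,0)$. It is analytic there if $\phi$ and $\kappa$ are. Moreover
$$
\rho\asymp(t^2+y^4)^{-3/2},\qquad p\asymp y^6(t^2+y^4)^{-5/2},\qquad |u|\le Cy. \tag{2.7}
$$
Thus $\rho$ and $p$ are both unbounded near the origin.

The conservation laws hold across the origin in the sense of distributions. To see this, remove the material ball $y<\delta$. The fluxes of mass and entropy through its boundary vanish. Those of momentum and energy are bounded by $Cpr^2(1+|u|)\le C\delta^2$. The mass, momentum, energy and entropy inside the ball tend to zero uniformly in $t$, and all the fluxes in (2.1) are integrable. We let $\delta\to0$. In particular no entropy is produced.

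So our problem is to find regular solutions on the closed interval $|\theta|\le\pi/2$.

## 3. Far-field solutions.

Let $\kappa$ be constant and let $\phi$ depend only on $\theta$. The flow is then self-similar and defined on all of space-time. Equation (2.5) is an ordinary differential equation, analytic and nonsingular wherever (2.6) holds. The value $\theta=0$ corresponds to the far field $r=\infty$, and also to the time $t=0$. We take
$$\kappa=\frac3{20},\qquad\phi(0)=1,\qquad\phi'(0)=0, \tag{3.1}$$
and denote the solution by $\phi_*$. It is even, so we need only consider $\theta>0$.

Put $s=\tan\theta$, $f(s)=\phi_*/\cos\theta$ and $g=3f-2sf'=\psi/\cos\theta$. Then $r=y^3f(s)$ with $s=t/y^2$, and (2.2) reads
$$f''=\kappa f^2\Bigl(4+2s\frac d{ds}\Bigr)(f^2g)^{-5/3}.$$
Since $g'=f'-2sf''$, this is
$$
(1-K)f''=f^{-4/3}g^{-5/3}\Bigl(\frac35-\frac{sf'}f-\frac{sf'}{2g}\Bigr),\qquad K=s^2f^{-4/3}g^{-8/3}. \tag{3.2}
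$$
The data are $f(0)=1$ and $f'(0)=0$. They give $f''(0)=\frac35\,3^{-5/3}$.

## 4. The intermediate field.

In the variables
$$V=\frac{sf'}f,\qquad Q=\frac{s^2}{f^4},$$
equation (3.2) is autonomous with respect to $\ln s$:
$$
s\frac{dV}{ds}=V(1-V)+\frac K{1-K}\,b(V),\qquad s\frac{dQ}{ds}=2Q(1-2V). \tag{4.1}
$$
Here
$$
K=\frac Q{G(V)},\qquad G(V)\equiv(3-2V)^{8/3},\qquad b(V)\equiv\frac95-\frac{47}{10}V+2V^2 .
$$
The sonic curve is $K=1$. We shall use the identity
$$V(1-V)+5b(V)=\tfrac92(1-2V)(2-V) \tag{4.2}$$
and the bounds
$$6.3<2^{8/3}\le G(V)\le3^{8/3}<18.9\qquad\text{for }0\le V\le\tfrac12 . \tag{4.3}$$
The outer inequalities in (4.3) amount to $6.3^3<256$ and $9<2.1^3$.

*4.1. The first region.* Let
$$\Omega_1=\Bigl\{0<V<\tfrac12,\quad 0<Q<\tfrac{21}2V\Bigr\}.$$
As $s\to0+$ our orbit tends to the origin, with $Q/V\to1/f''(0)=5\cdot3^{2/3}<\frac{21}2$. So it starts in $\Omega_1$. On the closure of $\Omega_1$ we have
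$$K\le\tfrac{21}4\,2^{-8/3}<\tfrac56 . \tag{4.4}$$

The side $Q=0$ is invariant. On the side $Q=\frac{21}2V$, $0<V\le\frac12$, we calculate
$$
\begin{aligned}
(G-Q)\,s\frac d{ds}\ln\frac QV&=(1-3V)(G-Q)-\tfrac{21}2\,b\\
&=(3V-1)(18.9-G)-\tfrac{21}2\,V(1.7-V).
\end{aligned}\tag{4.5}
$$
This is negative for $V\le\frac13$ by (4.3). For $\frac13<V\le\frac12$ we have $3V-1\le V$. The first product in the last line is then less than $12.6\,V$, while the second is at least $12.6\,V$. So (4.5) is negative on the whole side, and the orbit cannot leave through it.

By (4.2),
$$
s\frac{dV}{ds}=(1-\lambda)\,V(1-V)+\lambda\cdot\tfrac92(1-2V)(2-V),\qquad \lambda=\frac K{5(1-K)}. \tag{4.6}
$$
By (4.4), $\lambda$ is bounded by a constant less than $1$. Hence $V$ increases and reaches $\frac12$ at a finite $s$, with $K<\frac56$.

*4.2. The second region.* The orbit now enters
$$\Omega_2=\Bigl\{\tfrac12<V<1,\quad 0<K<\tfrac56\Bigr\}.$$
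We claim that it stays there. We examine the sides in turn.

- On $V=\frac12$ with $K<\frac56$, formula (4.6) gives $V'>0$.
- On $V=1$ with $K>0$ we have $V'<0$, since $b(1)=-\frac9{10}$.
- On $K=\frac56$ with $V>\frac12$ we have $\lambda=1$, so $V'<0$. Also $Q'<0$, and $G$ is a decreasing function of $V$. Hence $K'<0$.
- The side $K=0$ is invariant.

The corner $V=\frac12$, $K=\frac56$ is a stationary point and cannot be reached at a finite $s$. This proves the claim. In particular the orbit exists for all $s>0$.

In $\Omega_2$ the function $Q$ decreases, so it is constant on the $\omega$-limit set. Suppose this constant were positive. Then the limit set would be an invariant subset of $\{V=\frac12,\ Q\le\frac{21}4\}$, where $V'>0$, which is impossible. So $Q\to0$, and the first equation of (4.1) then gives $V\to1$. The point $(1,0)$ is a node with eigenvalues $-1$ and $-2$. We conclude that
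$$0<1-V\le C/s\qquad\text{as }s\to\infty. \tag{4.7}$$

## 5. Inner-field solutions.

The center of the flow is $s=\infty$, that is, $\theta=\pi/2$. Let $\sigma=1/s$ and $F(\sigma)=f(s)/s$. Then
$$
\frac{F'}F=s(1-V),\qquad F''=s^3f''=\frac{b(V)}{F^3\,G(V)\,(1-K)}. \tag{5.1}
$$
By (4.7), $F$ has a positive limit as $\sigma\to0$ and $F'$ is bounded. We have
$$\phi_*=F\sin\theta,\qquad \phi_*'=F\cos\theta-\frac{F'}{\sin\theta},\qquad\psi=(3-2V)\phi_* ,$$
and $K<\frac56$. So $(\theta,\phi_*,\phi_*')$ stays in a compact subset of the region (2.6) as $\theta\to\pi/2$. Since (2.5) has no singularity in that region, $\phi_*$ continues analytically past $\pi/2$.

Thus $\phi_*$ is regular and analytic on $[-\pi/2,\pi/2]$. At $t=0$ we have $r=y^3$, and the flow is
$$\rho=\tfrac13r^{-2},\qquad u=0,\qquad p=\tfrac3{20}\,3^{-5/3}\,r^{-4/3}. \tag{5.2}$$
A change of the units of mass and time makes both constants equal to $1$.

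We need one more sign. By (5.1), $F'>0$ for $\sigma>0$ and $F''(0)<0$. Hence $F'(0)>0$. Because $\phi_*$ is even, the numbers
$$\alpha_0\equiv\phi_*(-\pi/2)=F(0),\qquad\alpha_1\equiv\phi_*'(-\pi/2)=F'(0)$$
are both positive.

## 6. Solutions without self-similarity.

*6.1. An open condition on the data.* Consider smooth spherically symmetric data at $t=-1$, defined near $x=0$, with
$$
\rho=\rho_0+O(r^2),\qquad u=-r+u_3r^3+O(r^5),\qquad p=p_6r^6+O(r^8), \tag{6.1}
$$
where $\rho_0,u_3,p_6>0$. Any negative value of $u_r(0)$ can be brought to $-1$ by a change of the time unit. The number
$$\mu\equiv\frac{p_6}{\rho_0u_3^2}$$
is dimensionless. By changing the units of length and mass we may assume that $\rho_0=\alpha_0^{-3}$ and $u_3=\rho_0\alpha_1$.

We translate the data into the variables (2.3). The initial surface is the curve $\theta=-\pi/2+\arctan z$, on which $R^2=1+z^2$. By (2.3) and (2.4),
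$$
\phi=\frac r{yR},\qquad\phi_\theta=\frac{R^2u+r}{yzR},\qquad\kappa=\frac p{z^3\rho^{5/3}} .
$$
By (6.1) these are smooth even functions of $y$, hence smooth functions of $z$. We extend them smoothly to small negative $z$. Their values at $z=0$ are
$$\phi=\alpha_0,\qquad\phi_\theta=\alpha_1,\qquad\kappa=\mu\,(\alpha_0\alpha_1)^2. \tag{6.2}$$

On the line $z=0$, equation (2.5) is the ordinary differential equation of Section 3 with the constant $\kappa(0)$. For
$$\mu=\mu_*\equiv\tfrac3{20}(\alpha_0\alpha_1)^{-2}$$
its solution with the data (6.2) is $\phi_*$. By continuous dependence there is an open interval $\mathcal I\ni\mu_*$ such that the solution is regular on $[-\pi/2,\pi/2]$ for every $\mu\in\mathcal I$. Assume from now on that $\mu\in\mathcal I$.

Let $\phi_1=\phi_\theta$, $\phi_2=D\phi$ and $W=(\phi,\phi_1,\phi_2)$. Then (2.5) takes the form
$$
\begin{aligned}
\partial_\theta\phi&=\phi_1,\\
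\partial_\theta\phi_1-q\,D\phi_2&=B_1(\theta,z,W),\\
q\,\partial_\theta\phi_2-q\,D\phi_1&=-2q\cos2\theta\,\phi_1,
\end{aligned}\tag{6.3}
$$
where $q$ and $B_1$ are smooth for $\phi,\psi>0$. The field $D$ is tangent to the initial curve, so the data determine $\phi_2$ there. Conversely, (6.3) implies $\partial_\theta(\phi_2-D\phi)=0$. So its solution solves (2.5).

We straighten the initial curve by setting $\tau=\theta-\arctan z$. Then
$$D=2z\partial_z-d\,\partial_\tau,\qquad d=\sin2\theta+\frac{2z}{1+z^2},$$
and (6.3) becomes a symmetric system
$$
A^0W_\tau+zA^1W_z=B,\qquad
A^0=\begin{pmatrix}1&0&0\\0&1&qd\\0&qd&q\end{pmatrix},\quad
A^1=-2q\begin{pmatrix}0&0&0\\0&0&1\\0&1&0\end{pmatrix}. \tag{6.4}
$$
At $z=0$ the matrix $A^0$ is positive definite, because $qd^2=K<1$. Lemma A.1 of the Appendix gives a smooth solution for $|\tau|\le\pi/2$ and $|z|\le z_0$, with some $z_0>0$. After decreasing $z_0$ it is regular. This set covers all $t\ge-1$ and $y^2\le z_0$, and the argument of Section 2 applies to it.

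Along the characteristics of (6.4) we have $|dz/d\tau|\le C|z|$. So the label of a sound wave changes only by a bounded factor during the entire motion. The domain of dependence of a point with small $y>0$ therefore lies in a compact region that avoids the center. There $\rho$ and $p$ are positive, and the usual local uniqueness theorem applies. In a smaller material ball, our solution is thus the only classical one with these data, after the collapse as well as before it.

*6.2. Finite mass and energy.* Write $p=\varpi^5$ and $\rho=\varpi^3e^{-3S/5}$. As in Makino, Ukai and Kawashima [11], smooth flows satisfy
$$
\dot\varpi+\tfrac13\varpi\operatorname{div}\mathbf u=0,\qquad\dot{\mathbf u}+5e^{3S/5}\varpi\nabla\varpi=0,\qquad\dot S=0,
$$
where the dot is the material derivative. This system is symmetrizable hyperbolic without any lower bound on $\varpi$.

Choose smooth spherically symmetric data at $t=0$ that agree with (5.2) for $1\le r\le4$. We take $\varpi$ to be a positive Schwartz function, $\mathbf u=0$, and $S$ compactly supported. There is a solution in $H^\infty(\mathbb R^3)$ for $|t|\le\delta$, with $\varpi>0$; see [10, Chapter 2]. If $\delta$ is small, it agrees with the self-similar solution for $2\le r\le3$, by the finite speed of propagation.

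We use the self-similar solution for $r\le3$ and the new one for $r\ge2$. The resulting flow has finite mass and energy. It is smooth for $|t|\le\delta$ except at the origin.

Next we apply the projective symmetry [13]. With $\Lambda=1+t/\delta$, put
$$
\tilde\rho=\Lambda^{-3}\rho,\qquad\tilde{\mathbf u}=\Lambda^{-1}\Bigl(\mathbf u+\frac x\delta\Bigr),\qquad\tilde p=\Lambda^{-5}p,
$$
where $\rho,\mathbf u,p$ are evaluated at $(t/\Lambda,x/\Lambda)$. The new particle paths are $\Lambda X(t/\Lambda,Y)$, and the entropy of each particle is unchanged. Both the acceleration and $\nabla p/\rho$ are multiplied by $\Lambda^{-3}$, so we again have a solution. As $t$ runs over $[-\delta/2,\infty)$, the time $t/\Lambda$ runs over $[-\delta,\delta)$. Hence the new flow exists for all $t\ge-\delta/2$, and its only singular point is the origin.

## 7. Relativistic solutions with positive pressure.

*7.1. The equations.* Consider a perfect fluid in Minkowski space $\mathbb R^{1+3}$ with energy density $e$ and pressure
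$$p=e/\ell,\qquad\ell=1+\varepsilon .$$
Let $w\in(-1,1)$ be the radial velocity, and put
$$A=\frac{e^{1/(\ell+1)}}{\sqrt{1-w^2}},\qquad N=A^\ell(1-w^2)^{\varepsilon/2}.$$
A spherically symmetric $C^1$ flow with $e>0$ solves the relativistic Euler equations if
$$A_r+(Aw)_t=0,\qquad N_t+(Nw)_r+\frac{2Nw}r=0; \tag{7.1}$$
see [14, Section 2].

We look for solutions $w=w(\eta)$ and $A=r^{-m/\ell}\alpha(\eta)$, where $\eta=t/r\in\mathbb R$. With $L=\alpha'/\alpha$, system (7.1) becomes
$$
(w-\eta)L=\frac m\ell-w',\qquad(1-\eta w)\Bigl(\ell L-\frac{\varepsilon ww'}{1-w^2}\Bigr)=\eta w'-(2-m)w . \tag{7.2}
$$
The two coefficients of $L$ cannot vanish together when $|w|<1$. So (7.2) determines $L$, provided that $w$ satisfies the compatibility condition
$$
\Bigl[1-\eta^2+\varepsilon\frac{(1-\eta w)^2}{1-w^2}\Bigr]w'=m(1-w^2)+2w(w-\eta). \tag{7.3}
$$
This equation is nonsingular for $|\eta|<1$ and $\varepsilon\ge0$. It is invariant under the time reversal $(\eta,w)\to(-\eta,-w)$.

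With $\xi=1/\eta$, the solutions of (7.3) lie on the orbits of
$$
\dot\xi=\xi\Bigl[1-\xi^2-\varepsilon\frac{(\xi-w)^2}{1-w^2}\Bigr],\qquad\dot w=m(1-w^2)\xi-2w(1-\xi w). \tag{7.4}
$$
Up to a positive factor this is the system of [14].

The origin is a saddle of (7.4), with eigenvalues $1$ and $-2$. Near the origin its unstable manifold $\mathcal U$ is the graph of an odd analytic function $w(\xi)$, which depends analytically on $(\varepsilon,m)$. On $\mathcal U$ the first equation of (7.2) gives
$$\frac d{d\xi}\ln\bigl(|t|^{m/\ell}A\bigr)=\frac{mw/\ell+\xi w_\xi}{1-\xi w},$$
which is odd and analytic. So a solution that lies on $\mathcal U$ for small $|\xi|$ is analytic at the center for $t\ne0$, and has $e>0$ there.

*7.2. Explicit solutions for $\varepsilon=0$.* Fix an odd integer $n\ge3$, and let $\varepsilon=0$ and $m=1-1/n$. Then (7.1) is solved by $A=\Phi_t$ and $Aw=-\Phi_r$, where $\Phi$ is the spherical wave
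$$\Phi=\frac{|t+r|^{1+1/n}-|t-r|^{1+1/n}}r .$$
For $t\ge0$ let $h\in[-1,1)$ be the real $n$-th root of $(t-r)/(t+r)$. We obtain the curve $\Gamma$:
$$
\xi=\frac{1-h^n}{1+h^n},\qquad w=\frac{2n(1-h^{n+1})}{(n+1)(1-h)(1-h^n)}-\frac{1+h}{1-h}. \tag{7.5}
$$
Along $\Gamma$,
$$\frac{1-w}{1+w}=\frac{1-(n+1)h^n+nh^{n+1}}{n-(n+1)h+h^{n+1}} .$$
Both polynomials decrease on $[-1,1]$ and vanish at $h=1$. Hence $|w|<1$.

As $h\to1$ the curve tends to the origin, so its part with $\xi<1$ lies on $\mathcal U$. At $h=-1$ we have $\eta=0$ and $w=0$. At $h=0$ the curve passes through $(1,w_*)$, where $w_*=(n-1)/(n+1)$. Since $w=w_*-2h/(n+1)+O(h^2)$, near this point $\Gamma$ is an analytic graph over the $w$-axis:
$$\xi-1=c_n(w-w_*)^n\bigl(1+O(w-w_*)\bigr),\qquad c_n=2\Bigl(\frac{n+1}2\Bigr)^n. \tag{7.6}$$

*7.3. The sonic node.* For $\varepsilon=0$ and $m$ near $1-1/n$, the point $(1,m/(2-m))$ is a node of (7.4). Its eigenvalues are $-2$ and $-2(1-m)$. So for all $(\varepsilon,m)$ near $(0,1-1/n)$ there is a node $(\xi_P,w_P)$, which depends analytically on the parameters. The ratio $k$ of its eigenvalues satisfies
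$$k(0,m)=\frac1{1-m}. \tag{7.7}$$

Let $(\nu,1)$ be the slow eigenvector and $(1,\tilde\nu)$ the fast one. As the parameters tend to $(0,1-1/n)$, the first row of the Jacobian matrix is
$$\Bigl(-2+o(1),\ \ \varepsilon\Bigl[\frac2{(1+w_*)^2}+o(1)\Bigr]\Bigr),$$
and the slow eigenvalue tends to $-2/n$. Therefore
$$\nu=\varepsilon\Bigl[\frac n{(n-1)(1+w_*)^2}+o(1)\Bigr]. \tag{7.8}$$

We use the coordinates $(a,\zeta)$ defined by
$$\xi=\xi_P+\nu a+\zeta,\qquad w=w_P+a+\tilde\nu\zeta. \tag{7.9}$$
In them the orbits satisfy
$$\bigl(a+R_1(a,\zeta)\bigr)\frac{d\zeta}{da}=k\zeta+R_2(a,\zeta), \tag{7.10}$$
where $R_1$ and $R_2$ are analytic, also in the parameters, and vanish to second order. For $\varepsilon=0$ the line $\zeta=0$ is the invariant line $\xi=1$.

Lemma A.2 of the Appendix provides an exponent $m=m(\varepsilon)$ for which $\mathcal U$ runs into the node along an analytic solution $\zeta_\varepsilon(a)$ of (7.10). This solution is defined for $|a|\le a_0$, with $a_0$ independent of $\varepsilon$, and
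$$\zeta_\varepsilon'(a)\ge c_na^{n-1}-C\varepsilon|a| . \tag{7.11}$$
We fix this exponent.

*7.4. The global construction.* Let $\varepsilon>0$ be small. Between the origin and the line $a=-a_0$, the manifold $\mathcal U$ is close to $\Gamma$ and stays away from $\xi=1$. So it is a graph over $\xi$. Along $\zeta=\zeta_\varepsilon(a)$, formulas (7.8), (7.9) and (7.11) give
$$\frac{d\xi}{da}\ge c\,\varepsilon+c_na^{n-1}-C\varepsilon|a|>0\qquad(|a|\le a_0), \tag{7.12}$$
with $c>0$. Indeed, the first term dominates the third when $|a|\le c/(2C)$. For the remaining $a$ the second term dominates it, since $n-1$ is even and $\varepsilon$ is small. So $w$ is an analytic function of $\xi$ across the node. To leading order the curve is $\xi-\xi_P=\nu a+c_na^n$, a smooth self-similar profile of the Burgers equation [4].

Beyond $a=a_0$, the curve $\Gamma$ solves (7.3) on a compact subinterval of $0\le\eta<1$, where the equation is nonsingular. By smooth dependence our orbit continues to $\eta=0$. We have obtained an analytic solution $w_-(\eta)$ for $\eta\ge0$. It lies on $\mathcal U$ for large $\eta$, and $w_-(0)=O(\varepsilon)$.

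Now let $w_+$ be the solution of (7.3) with $w_+(0)=-w_-(0)$. For the same reason it reaches the line $a=a_0$, at a distance $O(\varepsilon)$ from $w_-$. By Lemma A.3 it continues into the node as a graph $\zeta=\zeta_\varepsilon+\mathcal E$, with
$$|\mathcal E^{(j)}(a)|\le C_j\,\varepsilon\,a^{k-j}\qquad(0<a\le a_0,\ j\ge0).$$
We put $\mathcal E=0$ for $a\le0$, so that the curve goes on along $\mathcal U$. Since $k>n-1\ge2$, the function $\mathcal E$ is of class $C^{n-1}$ and $|\mathcal E'|\le C\varepsilon|a|$. Thus (7.12) holds for this curve as well. Hence $w_+$ is defined for all $\eta\ge0$. It is analytic except at $\eta=1/\xi_P$, where it is of class $C^{n-1}$.

Finally we set
$$w(\eta)=w_+(\eta)\quad(\eta\ge0),\qquad w(\eta)=-w_-(-\eta)\quad(\eta\le0).$$
This solves (7.3) on $\mathbb R$, with $\sup|w|<1$. It is analytic at $\eta=0$, by uniqueness at a nonsingular point. We recover $\alpha>0$ from (7.2), and it is as smooth as $w$.

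The energy density is positive and continuous away from the origin. It is homogeneous of degree $-\beta$, where
$$\beta=m\,\frac{\ell+1}\ell=2-\frac2n+O(\varepsilon).$$
The flux of energy and momentum through a space-time sphere of radius $\delta$ about the origin is $O(\delta^{3-\beta})$. So the conservation laws hold across the origin.

## 8. Conclusions.

We collect what has been proved in Sections 2–7 and the Appendix. Every solution below satisfies the conservation laws in the sense of distributions across its singular point.

**Theorem.** (I). *Consider the Euler equations* (2.1) *of a monatomic gas in three dimensions.*

(I.a). *There is a self-similar solution on $\mathbb R\times\mathbb R^3$ that is real-analytic except at $(t,x)=(0,0)$, with*
$$\rho=|x|^{-2},\qquad\mathbf u=0,\qquad p=|x|^{-4/3}\qquad\text{at }t=0 .$$
*Its density is positive, and its pressure is positive for $x\ne0$.*

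(I.b). *There is a nonempty open interval $\mathcal I\subset(0,\infty)$ with the following property. Let smooth spherically symmetric data at $t=-1$ satisfy* (6.1), *with $\rho_0,u_3,p_6>0$ and $p_6/(\rho_0u_3^2)\in\mathcal I$. Then in some material ball about the center there is a solution for all $t\ge-1$ that is $C^\infty$ except at $(0,0)$. Its density and pressure blow up at that point according to* (2.7).

(I.c). *There are $C^\infty$ data on $\mathbb R^3$, with positive density and finite mass and energy, that have a solution for all later times which is $C^\infty$ except at exactly one point of space-time. The density and the pressure are unbounded near that point.*

*In all three cases every particle keeps its entropy.*

(II). *For each odd integer $n\ge3$ there is an $\varepsilon_n>0$ with the following property. For $0<\varepsilon<\varepsilon_n$, the relativistic Euler equations with $p=e/(1+\varepsilon)$ have a spherically symmetric self-similar solution on $\mathbb R^{1+3}$ with*
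$$C^{-1}(|t|+|x|)^{-\beta}\le e\le C(|t|+|x|)^{-\beta},\qquad1<\beta<2,$$
*and with speed bounded away from that of light. This solution is of class $C^{n-1}$ except at the origin. It is real-analytic off the outgoing sound cone $\{|x|=\xi_Pt,\ t\ge0\}$, and in particular for all $t<0$.*

## Appendix. Three local lemmas.

**Lemma A.1.** *Consider a system*
$$A^0(\tau,z,W)W_\tau+zA^1(\tau,z,W)W_z=B(\tau,z,W)$$
*with symmetric matrices. Let $\overline W(\tau)$, $\tau_0\le\tau\le\tau_1$, solve the ordinary differential equation obtained at $z=0$. Suppose that the coefficients are smooth and $A^0$ is positive definite near the curve $(\tau,0,\overline W(\tau))$. Then for any smooth $W_0(z)$ with $W_0(0)=\overline W(\tau_0)$, there are $\delta>0$ and a smooth solution on $[\tau_0,\tau_1]\times[-\delta,\delta]$ with $W(\tau_0,\cdot)=W_0$.*

**Proof.** The operator $z\partial_z$ is invariant under the scaling $z=\delta x$. Take $\chi\in C_c^\infty(\mathbb R)$ with $\chi(x)=x$ for $|x|\le1$. We solve on the whole line
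$$
A^0(\tau,\delta\chi,W)W_\tau+\chi A^1(\tau,\delta\chi,W)W_x=B(\tau,\delta\chi,W),\qquad W(\tau_0,x)=W_0(\delta\chi(x)).
$$
The difference $U=W-\overline W$ satisfies a symmetric hyperbolic system with data of size $O(\delta)$ in $H^2(\mathbb R)$. The right-hand side of that system is a smooth function of $(\tau,\delta\chi,U)$ which vanishes when $\delta\chi=0$ and $U=0$.

As long as $\|U\|_{H^2}$ stays below a fixed small constant, the standard energy estimate gives
$$\|U(\tau)\|_{H^2}\le C\delta+C\int_{\tau_0}^\tau\|U(\tau')\|_{H^2}\,d\tau',$$
with $C$ independent of $\delta$. So $\|U\|_{H^2}=O(\delta)$. This norm controls $U$ in $C^1$. For small $\delta$, the local existence theorem and the continuation principle [10, Chapter 2] therefore give a smooth solution up to $\tau_1$. We restrict it to $|x|\le1$. ∎

The next two lemmas use the notation of Section 7.3. We keep the parameters so close to $(0,1-1/n)$ that $|k-n|\le\frac12$.

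**Lemma A.2.** *For sufficiently small $a_0>0$ there are analytic functions $m(\varepsilon)$ and $\zeta_\varepsilon(a)$, defined for small $|\varepsilon|$ and $|a|\le a_0$, with the following properties. We have $m(0)=1-1/n$, and the graph of $\zeta_0$ lies on $\Gamma$. For $m=m(\varepsilon)$, the function $\zeta_\varepsilon$ solves* (7.10) *and is $O(a^2)$, and its graph lies on $\mathcal U$ for $a<0$. Inequality* (7.11) *holds for $\varepsilon\ge0$.*

**Proof.** Since $k\ne2,\dots,n-1$, we can determine successively the coefficients of a polynomial $P(a)=\sum_{j=2}^{n-1}p_ja^j$ so that
$$\bigl(a+R_1(a,P)\bigr)P'-kP-R_2(a,P)=J\,a^n+O(a^{n+1}).$$
The numbers $p_j$ and $J$ are analytic in $(\varepsilon,m)$. They vanish for $\varepsilon=0$, because $\zeta=0$ is then a solution.

We substitute $\zeta=P+a^n\omega$ into (7.10). We have $R_i(a,\zeta)-R_i(a,P)=O(a^{n+1})$ and $R_1(a,\zeta)=O(a^2)$. So we obtain
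$$a\omega'=(k-n)\omega-J+aH(a,\omega). \tag{A.1}$$
Here $H$ is bounded and holomorphic in all its variables, including the parameters, for small $|a|$ and $|\omega-c_n|\le c_n$.

For $|\omega_0-c_n|\le c_n/4$ consider the equation
$$\omega(a)=\omega_0+a\int_0^1x^{\,n-k}H\bigl(xa,\omega(xa)\bigr)\,dx . \tag{A.2}$$
If $a_0$ is small, the right-hand side is a contraction on the holomorphic functions on $|a|<2a_0$ with $|\omega-c_n|\le c_n/2$. The fixed point depends analytically on $(\omega_0,\varepsilon,m)$. On $|a|\le a_0$ it satisfies
$$\omega=\omega_0+O(a),\qquad\partial\omega/\partial\omega_0=1+O(a),\qquad a\omega'=O(a).$$
It solves $a\omega'=(k-n)(\omega-\omega_0)+aH$. So it solves (A.1) exactly when
$$(k-n)\,\omega_0-J=0. \tag{A.3}$$

At $(\varepsilon,m)=(0,1-1/n)$ we have $k=n$ and $J=0$. By (7.6), the curve $\Gamma$ is then the fixed point with $\omega_0=c_n$. It crosses the line $a=-a_0$ transversally, at a point of $\mathcal U$.

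For nearby parameters, $\mathcal U$ therefore crosses this line at a point that depends analytically on $(\varepsilon,m)$. Since $\partial\omega/\partial\omega_0\ne0$, there is an analytic function $\omega_0(\varepsilon,m)$ for which the graph of $P+a^n\omega$ passes through that point.

We insert this function into (A.3). For $\varepsilon=0$ the left-hand side is, by (7.7),
$$\Bigl(\frac1{1-m}-n\Bigr)\,\omega_0(0,m).$$
It vanishes at $m=1-1/n$, with derivative $n^2c_n\ne0$. The implicit function theorem gives an analytic solution $m(\varepsilon)$ of (A.3).

The corresponding function $\zeta_\varepsilon=P+a^n\omega$ solves (7.10). For $a<0$ its graph is an orbit that meets $\mathcal U$, so it lies on $\mathcal U$. Finally,
$$\zeta_\varepsilon'=P'+a^{n-1}(n\omega+a\omega').$$
Here $|P'|\le C\varepsilon|a|$, and $n\omega+a\omega'\ge c_n$ for small $a_0$. This is (7.11). ∎

**Lemma A.3.** *Let $a_0$ be sufficiently small and $m=m(\varepsilon)$. Let $\zeta_\varepsilon+\mathcal E$ be a solution of* (7.10) *with $\mathcal E(a_0)=O(\varepsilon)$. Then for small $\varepsilon>0$ it exists on $(0,a_0]$, and*
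$$|\mathcal E^{(j)}(a)|\le C_j\,\varepsilon\,a^{k-j}\qquad\text{for every }j\ge0 .$$

**Proof.** Write $\mathcal E=av$. For $|v|\le1$ and $\zeta=\zeta_\varepsilon+av$, the slope $d\zeta/da$ given by (7.10) equals $kv$ plus $a$ times an analytic function of $(a,v,\varepsilon)$. Subtracting the same expression with $v=0$, we find
$$av'=v\,\bigl(k-1+a\,\tilde H(a,v,\varepsilon)\bigr), \tag{A.4}$$
with $\tilde H$ analytic and bounded.

Since $k-1\ge\frac32$ and $a_0$ is small, $|v|$ decreases as $a$ decreases. So $v$ exists on $(0,a_0]$, and integration of (A.4) gives $|v|\le C\varepsilon a^{k-1}$. Applying $a\,d/da$ repeatedly to (A.4), we get $|(a\,d/da)^jv|\le C_j|v|$. The bounds on $\mathcal E=av$ follow. ∎
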